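\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\dist}[1]{\|#1\|_{\TT}}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\dd}{\,{\rm d}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title[Sharp maximal estimates]
{Sharp maximal estimates for averages over \\ integer and prime points on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The discrete maximal function of a non-singular integral form of degree $k\ge3$ in $n>k2^k$ variables is shown to be bounded on $\ell^s(\ZZ^n)$ exactly when $s>n/(n-k)$, both for integer points and for points with prime coordinates. For sums of $k$th powers, $k\ge2$, it suffices that $n>2k(k-1)$.
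\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a form of degree $k\ge2$ in $n$ variables with integer coefficients, and let
\[
B=n-\dim\{x\in\CC^n:\nabla F(x)=0\}
\]
be its Birch rank, so that $B=n$ when $F$ is non-singular. For $N\in\NN$ and $\lambda\in\ZZ$ we consider the averages over integer points
\[
A_{N,\lambda}f(x)=N^{k-n}\sum_{\substack{y\in\ZZ^n,\ |y|\le N\\ F(y)=\lambda}}f(x-y),
\]
and the averages over prime points
\[
A'_{N,\lambda}f(x)=N^{k-n}(\log N)^n\sum_{\substack{y\in(\pm\PP)^n,\ |y|\le N\\ F(y)=\lambda}}f(x-y),
\]
where $\PP$ is the set of prime numbers. We put
\[
A_*f=\sup_{N,\lambda}|A_{N,\lambda}f|,\qquad A'_*f=\sup_{N,\lambda}|A'_{N,\lambda}f|.
\]
In the literature one takes $N\simeq\lambda^{1/k}$, divides by the (weighted) number of solutions, and keeps the values of $\lambda$ for which this number has the expected order of magnitude. The maximal functions obtained in that way are dominated by $A_*$ and $A_*'$. The $k$-spheres $|y_1|^k+\dots+|y_n|^k=\lambda$ are covered by treating each orthant separately.

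Such operators were introduced by Magyar \cite{mag1}. For sums of $n\ge5$ squares, Magyar, Stein and Wainger \cite{msw} proved boundedness on $\ell^s(\ZZ^n)$ for $s>n/(n-2)$, and Ionescu \cite{ion} added the restricted weak type at the endpoint. For recent work on the quadratic case see \cite{bss,hy}. In any degree, a point mass shows that
\begin{equation}\label{eq:range}
s>\frac{n}{n-k}
\end{equation}
is necessary. For $k$-spheres in sufficiently high dimension, \eqref{eq:range} has been conjectured to be sufficient, see Hughes \cite{hug1} and Anderson, Cook, Hughes and Kumchev \cite{achk1}. The same conjecture for prime points is made in \cite{achk2}.

To our knowledge, for $k\ge3$ neither conjecture was known in any dimension. The best range for $k$-spheres is that of \cite{achk1}, which improves on \cite{hug1,hug2}. As $n\to\infty$ it has the shape
\begin{equation}\label{eq:old}
s>1+\big(\min\{2^{k-2},k(k-1)/2\}+o(1)\big)\frac kn,
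\end{equation}
whereas \eqref{eq:range} asks for the coefficient $1$. For prime points, \cite{achk2} gives a partial range when $k\ge3$, and requires $n\ge7$ when $k=2$. For non-singular forms in $n>(k-1)2^k$ variables Magyar \cite{mag2} proved the $\ell^2$ estimate. Sparse sets of values $\lambda$ are studied in \cite{cook,ch}.

We prove both conjectures.

\begin{maintheorem}\label{thm:A}
Let $k\ge2$, $n>2k(k-1)$ and $F(y)=y_1^k+\dots+y_n^k$. For every $s>n/(n-k)$ there is $C_s>0$ such that
\[
\|A_*f\|_{\ell^s}+\|A_*'f\|_{\ell^s}\le C_s\|f\|_{\ell^s}
\]
for all $f\in\ell^s(\ZZ^n)$. Both operators are unbounded for $s\le n/(n-k)$.
\end{maintheorem}

For $k=2$ this includes the missing cases of five and six squares of primes. The diagonal structure is needed only to keep the number of variables small.

\begin{maintheorem}\label{thm:B}
Let $k\ge3$ and $B>k2^k$. Then $A_*$ and $A'_*$ are bounded on $\ell^s(\ZZ^n)$ for every $s>B/(B-k)$. For non-singular $F$ this range is sharp.
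\end{maintheorem}

The hypothesis is close to the condition $B>(k-1)2^k$ under which Birch \cite{birch} counts the solutions of $F(y)=\lambda$. With somewhat more variables we also reach the endpoint.

\begin{maintheorem}\label{thm:C}
Let $k\ge3$ and $B>3k2^{k-1}$. There is $C>0$ such that for every finite set $E\subset\ZZ^n$ and every $\alpha>0$
\[
\#\{x\in\ZZ^n:A_*\ind{E}(x)>\alpha\}\le C\alpha^{-B/(B-k)}\,\#E .
\]
For non-singular $F$ the same estimate for $A'_*$ is false.
\end{maintheorem}

By Calder\'on's transference these bounds hold for $n$ commuting invertible measure preserving transformations. Hence, in the dimensions above, each of the $L^2$ pointwise ergodic theorems of \cite{mag2,hug1,achk2} extends, under its own hypotheses, to $L^s$ for all $s>n/(n-k)$. We do not expect our conditions on the dimension to be optimal for $k\ge3$, and we make no claim below them.

The proof is built on an idea of Mirek, Trojan and Zorin-Kranich \cite[Section 2]{mtz}. They treat all reduced fractions with one denominator $b$ together, and M\"obius inversion bounds their contribution on every $\ell^s$ at the cost $b^\epsilon$. For the primes this contribution carries a coefficient of size $b^{-1+\epsilon}$. A whole dyadic block of denominators therefore costs almost nothing, and interpolation with an orthogonality estimate on $\ell^2$ produces a gain. Only the size of the coefficients matters here. So the argument applies to sieve majorants whose coefficients change with the scale, and it tolerates a further periodic factor. This is shown in Section \ref{sec:2}.

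Section \ref{sec:3} contains the second ingredient. The range \eqref{eq:old} comes from interpolating between $\ell^1$ and a bound for Weyl sums, and to reach \eqref{eq:range} on that route one would need square root cancellation. We instead estimate the oscillatory kernels of the circle method directly on $\ell^s$. This requires only a high moment of the differenced Weyl sums, which can be bounded with no essential loss. Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:4}. The endpoint and the negative statements are treated in Section \ref{sec:5}.

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $F$, on the exponents and on $\epsilon$. The letter $\epsilon$ denotes an arbitrarily small positive number, and $\delta$ denotes some positive number; both may change from line to line. We set $e(x)=e^{2\pi ix}$ and $\DD=\{1,2,4,\dots\}$. For a vector $x$, $|x|$ is the maximum norm and $\dist{x}$ is the distance to the nearest integer point. For a function $\Psi$ on $\RR^n$ we put $\Psi_N(x)=N^{-n}\Psi(x/N)$. The Hardy--Littlewood maximal operator is $\mathcal M$.

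The norm of $f\mapsto K*f$ on $\ell^s(\ZZ^n)$ is $\|K\|_{s\to s}$. It is the same for conjugate exponents, it is non-increasing in $s\in[1,2]$, and it does not change when $K(y)$ is multiplied by $e(\xi\cdot y)$.

\section{Maximal bounds}\label{sec:2}
We begin with some arithmetic. Let $A_q=\{1\le a\le q:(a,q)=1\}$, and let $\mu$, $\varphi$ and $\tau$ be the M\"obius, Euler and divisor functions. We shall use $\tau(q)\lesssim q^\epsilon$ and $\varphi(q)\gtrsim q^{1-\epsilon}$. The Ramanujan sum
\begin{equation}\label{eq:mob}
c_b(y)=\sum_{a\in A_b}e(ay/b)=\sum_{d\mid b}\mu(b/d)\,d\,\ind{d\mid y}
\end{equation}
is multiplicative in $b$. For $b\in\NN^n$ and $y\in\ZZ^n$ we set $\pr b=b_1\cdots b_n$ and $c_b(y)=\prod_ic_{b_i}(y_i)$. Products and divisibility of vectors are understood coordinatewise.

If $\chi:\ZZ^n\to\CC$ has period $q$ in each variable, we denote by $\|\chi\|_{(s)}$ the norm of the operator
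\[
f\mapsto q^{-n}\sum_{y\in(\ZZ/q\ZZ)^n}\chi(y)f(\cdot-y)
\]
on $\ell^s((\ZZ/q\ZZ)^n)$. It does not depend on the choice of the period, and it is at most the mean value of $|\chi|$. It dominates $q^{-n}\sup|\chi|$, which is the modulus of a matrix entry. It also dominates the Fourier coefficients of $\chi$, which are the eigenvalues. If $\chi$ and $\chi'$ have coprime periods, the Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
\|\chi\chi'\|_{(s)}\le\|\chi\|_{(s)}\|\chi'\|_{(s)} .
\end{equation}
From \eqref{eq:mob} we get
\begin{equation}\label{eq:ram}
\|c_b\|_{(s)}\le\tau(b_1)\cdots\tau(b_n)\lesssim\pr b^\epsilon .
\end{equation}

Fix a Schwartz function $\rho$ on $\RR^n$ with integral $1$ whose Fourier transform is supported in $(-1/2,1/2)^n$, and put $\phi=\rho*\rho$. The following is a form of \cite[Proposition 2.2]{msw}.

\begin{lemma}\label{lem:per}
If $s\in(1,\infty)$, $\chi$ is $q$-periodic and $L\ge q$, then $\|\chi\phi_L\|_{s\to s}\lesssim\|\chi\|_{(s)}$.
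\end{lemma}
\begin{proof}
Let $r=s/(s-1)$ and let $f,g$ be finitely supported. For $v\in\RR^n$ and $z\in(\ZZ/q\ZZ)^n$ put
\[
f^v(z)=\sum_{y\equiv z}\rho_L(v-y)f(y),\qquad g^v(z)=\sum_{x\equiv z}\rho_L(x-v)g(x).
\]
Then
\begin{align*}
\Big|\sum_{x,y}g(x)(\chi\phi_L)(x-y)f(y)\Big|
&=\Big|\int_{\RR^n}\sum_{z,z'}g^v(z')\chi(z'-z)f^v(z)\dd v\Big|\\
&\le q^n\|\chi\|_{(s)}\int_{\RR^n}\|f^v\|_{\ell^s}\|g^v\|_{\ell^r}\dd v .
\end{align*}
Since $\sum_{y\equiv z}|\rho_L(v-y)|\lesssim q^{-n}$, H\"older's inequality gives
\[
\Big(\int_{\RR^n}\|f^v\|_{\ell^s}^s\dd v\Big)^{1/s}\lesssim q^{-n/r}\|f\|_{\ell^s},\qquad
\Big(\int_{\RR^n}\|g^v\|_{\ell^r}^r\dd v\Big)^{1/r}\lesssim q^{-n/s}\|g\|_{\ell^r},
\]
and the lemma follows.
\end{proof}

For the rest of this section we fix $s_0\in(1,2)$ and $\gamma>2$. Let $U\ge1$, and let $\Psi$ be a smooth function supported in $[-2,2]^n$ such that
\begin{equation}\label{eq:Psi}
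|\Psi|\le1,\qquad|\nabla\Psi|\lesssim U,\qquad
\|\Psi*f\|_{L^{s_0}(\RR^n)}\lesssim U^{-\gamma}\|f\|_{L^{s_0}(\RR^n)} .
\end{equation}
The constants below depend on $\Psi$ and $U$ only through the constants in \eqref{eq:Psi}.

\begin{proposition}\label{prop:cont}
There is $\delta\in(0,1)$ such that for $s\in[s_0,2]$
\[
\Big\|\sup_{N\in\DD}|\Psi_N*f|\Big\|_{L^s}\lesssim U^{-1-\delta}\|f\|_{L^s}.
\]
\end{proposition}
\begin{proof}
By duality and interpolation the last bound in \eqref{eq:Psi} holds on $L^s$, and $|\widehat\Psi|\lesssim U^{-\gamma}$. With $\Delta=\phi-\phi_2$ we write
\[
\Psi=\Psi*\phi+\sum_{l\ge1}\Psi*\Delta_{2^{-l}} .
\]
The function $\Psi*\phi$ is both $O(U^{-\gamma})$ and $O((1+|x|)^{-2n-2})$, so its maximal function is $O(U^{-\gamma/2}\mathcal Mf)$.

For the other terms we interpolate as in \cite{nsw}. The map $(f^N)_N\mapsto(\Psi_N*f^N)_N$ has norm $O(U^{-\gamma})$ on $L^s(\ell^s)$. By the maximal theorem it has norm $O(1)$ on $L^s(\ell^\infty)$. Hence its norm on $L^s(\ell^2)$ is $O(U^{-\gamma s/2})$. Taking $f^N=\Delta_{2^{-l}N}*f$ and using the Littlewood--Paley inequality, we see that the maximal operator of $\Psi*\Delta_{2^{-l}}$ has norm $O(U^{-\gamma/2})$. Since $\Delta$ has integral zero, we also have
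\[
|\Psi*\Delta_{2^{-l}}(x)|\lesssim U2^{-l}(1+|x|)^{-n-1},
\]
so the same norm is $O(U2^{-l})$. Summing the smaller of the two bounds over $l$ gives $O(U^{-\gamma/2}\log(2U))$, which suffices because $\gamma>2$.
\end{proof}

For $q\in\NN$ and an integer $t\ge0$ let
\[
\mathscr B_t(q)=\big\{b\in\NN^n:2^t\le\pr b<2^{t+1},\ (\pr b,q)=1\big\}.
\]
The divisor bound gives $\#\mathscr B_t(q)\lesssim2^{(1+\epsilon)t}$. The next result is our version of the argument in \cite[Section 2]{mtz}. The factorization used in its proof goes back to \cite{msw}.

\begin{theorem}\label{thm:block}
For every $s\in(s_0,2]$ there is $\delta>0$ with the following property. If $\chi$ is $q$-periodic, $t\ge0$ and $N_0=(2^{t+1}qU)^{n+5}$, then
\[
\Big\|\sum_{b\in\mathscr B_t(q)}\ \sup_{N\in\DD,\,N\ge N_0}\big|(\chi c_b\Psi_N)*f\big|\Big\|_{\ell^s}
\lesssim2^{(1-\delta)t}\,U^{-1-\delta}\,\|\chi\|_{(s_0)}\|f\|_{\ell^s}.
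\]
\end{theorem}
\begin{proof}
Let $L=4^{t+1}q$. Fix $b\in\mathscr B_t(q)$. The function $g_b=\chi c_b$ has period $D=q\pr b\le L$. Put $\Psi^D_N=D^n\ind{D\ZZ^n}\Psi_N$. Then
\[
\Psi_N^D*(g_b\phi_L)(y)=g_b(y)\sum_{z\in D\ZZ^n}D^n\phi_L(y-z)\Psi_N(z),
\]
and $\sum_{z\in D\ZZ^n}D^n\phi_L(y-z)=1$ by Poisson summation. The gradient bound for $\Psi$ and the decay of $\phi$ give, for $N\ge N_0$,
\[
\big|\Psi_N^D*(g_b\phi_L)(y)-g_b(y)\Psi_N(y)\big|
\lesssim\sup|g_b|\,\frac{UL}{N_0}\,N^{-n}\Big(1+\frac{|y|}N\Big)^{-n-1}.
\]
Since $\sup|g_b|\le2^{t+1}q^n\|\chi\|_{(s_0)}$, the choice of $N_0$ yields
\begin{equation}\label{eq:factor}
\sup_{N\ge N_0}|(g_b\Psi_N)*f|\lesssim\mathcal S_D\big((g_b\phi_L)*f\big)+4^{-t}U^{-2}\|\chi\|_{(s_0)}\mathcal Mf,
\end{equation}
where $\mathcal S_Df=\sup_{N\ge N_0}|\Psi_N^D*f|$ and $N$ runs over $\DD$. The last term in \eqref{eq:factor} is acceptable after summation over $b$.

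On each coset of $D\ZZ^n$, the operator $\mathcal S_D$ is a copy of the maximal operator on $\ZZ^n$ with kernels $\Psi_{N/D}$. Extend $f$ from $\ZZ^n$ to a function constant on unit cubes. The discrete convolution at $x$ and the continuous convolution at any point of $x+[0,1)^n$ then differ by $O(UDN_0^{-1}\mathcal Mf(x))$, and $UDN_0^{-1}\le U^{-2}$. By Proposition \ref{prop:cont} and a dilation, $\mathcal S_D$ has norm $O(U^{-1-\delta})$ on $\ell^{s_0}$ and on $\ell^2$.

On $\ell^{s_0}$ we use Lemma \ref{lem:per} together with \eqref{eq:crt} and \eqref{eq:ram}, and obtain
\begin{equation}\label{eq:s0}
\sum_{b\in\mathscr B_t(q)}\|(g_b\phi_L)*f\|_{\ell^{s_0}}\lesssim2^{(1+\epsilon)t}\|\chi\|_{(s_0)}\|f\|_{\ell^{s_0}} .
\end{equation}
On $\ell^2$ we note that $g_b$ is a combination of characters with frequencies
\[
(l_i/q+a_i/b_i)_{i=1}^n,\qquad 1\le l_i\le q,\quad a_i\in A_{b_i},
\]
and with coefficients bounded by $\|\chi\|_{(s_0)}$. As $(\pr b,q)=1$, different triples $(l,a,b)$ give different points of $\TT^n$. Their mutual distances exceed $1/L$. Thus the corresponding translates of $\widehat\phi(L\,\cdot)$ have disjoint supports. By the Cauchy--Schwarz inequality and Plancherel's theorem,
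\begin{equation}\label{eq:s2}
\sum_{b\in\mathscr B_t(q)}\|(g_b\phi_L)*f\|_{\ell^2}\lesssim2^{(1/2+\epsilon)t}\|\chi\|_{(s_0)}\|f\|_{\ell^2} .
\end{equation}
We insert \eqref{eq:s0} and \eqref{eq:s2} into \eqref{eq:factor}, interpolate, and take $\epsilon$ small.
\end{proof}

\section{Estimates of the kernels}\label{sec:3}
Fix a smooth function $\eta$ on $\RR$ with $\ind{[-1,1]}\le\eta\le\ind{[-2,2]}$, and let $\psi(x)=\prod_i\eta(x_i)$. For $N\in\NN$ and $\theta\in\TT$ we define
\[
K_{N,\theta}(y)=\psi_N(y)e(\theta F(y)),\qquad
Q_N(\theta)=\min_{q\in\NN}\max\big\{q,N^k\dist{q\theta}\big\}.
\]
If $q$ attains the minimum, then
\begin{equation}\label{eq:param}
\theta=a/q+uN^{-k},\qquad a\in A_q,\qquad Q_N(\theta)=q\max\{1,|u|\}.
\end{equation}
The set $\{Q_N\le Y\}$ has measure at most $2Y^2N^{-k}$. Therefore, for $\gamma>2$ and $Y\ge1$,
\begin{equation}\label{eq:tail}
\int_{\{Q_N>Y\}}Q_N(\theta)^{-\gamma}\dd\theta\lesssim Y^{2-\gamma}N^{-k}.
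\end{equation}
Let $\mathscr D_q$ be the set of $d\in\NN^n$ whose coordinates are square-free divisors of $q$. For $a\in A_q$ and $d\in\mathscr D_q$ we put
\[
\chi_{a/q,d}(y)=e(aF(y)/q)\ind{d\mid y}.
\]
In this section $s\in(1,2)$ and $r=s/(s-1)$.

\begin{theorem}\label{thm:kernel}
Assume one of the following:
\begin{enumerate}
\item[(a)] $F(y)=y_1^k+\dots+y_n^k$, $r\ge2(k-1)$, and $2<\gamma<\frac{2n}{kr}$;
\item[(b)] $k\ge3$, $m\in\{2,3\}$, $r\ge m2^{k-1}$, and $\gamma=\frac{mB}{(m+k-2)r}>2$.
\end{enumerate}
Then
\begin{equation}\label{eq:H1}
\|K_{N,\theta}\|_{s\to s}\lesssim Q_N(\theta)^{-\gamma}\qquad\text{if }Q_N(\theta)\le N,
\end{equation}
and for all prime powers $q=p^j$, all $a\in A_q$ and all $d\in\mathscr D_q$,
\begin{equation}\label{eq:H2}
\|\chi_{a/q,d}\|_{(s)}\lesssim p^{-j\gamma}+p^{-1-j\gamma/2}.
\end{equation}
If $B>kr$, then moreover, for some $\delta>0$,
\begin{equation}\label{eq:H3}
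\int_{\{Q_N>N\}}\|K_{N,\theta}\|_{s\to s}\dd\theta\lesssim N^{-k-\delta}.
\end{equation}
\end{theorem}

The starting point is a $TT^*$ bound followed by localization, a device familiar from the work of Fefferman and Stein on Bochner--Riesz means \cite{fef}.

\begin{lemma}\label{lem:TT}
Let $K$ be supported in $\{y\in\ZZ^n:|y|\le2N\}$, and let
\[
S_h=N^n\sum_yK(y+h)\overline{K(y)}.
\]
Then
\[
\|K\|_{s\to s}^r\lesssim N^{-n}\sum_{|h|\le4N}|S_h|^{r/2}.
\]
\end{lemma}
\begin{proof}
Let $Tf=K*f$. The kernel of $TT^*$ is $N^{-n}S_h$, so Young's inequality gives
\[
\|T\|^2_{\ell^2\to\ell^r}=\|TT^*\|_{\ell^s\to\ell^r}\le N^{-n}\Big(\sum_h|S_h|^{r/2}\Big)^{2/r}.
\]
If $f$ is supported in a cube of side $N$, then $\|f\|_{\ell^2}\lesssim N^{n/2-n/r}\|f\|_{\ell^r}$. We split a general $f$ into such pieces. Their images have bounded overlap, so the asserted bound holds for $\|K\|_{r\to r}=\|K\|_{s\to s}$.
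\end{proof}

For general forms we adapt Birch's method \cite{birch}. The difference is that the first differencing parameter is kept apart from the others and is shared by $m$ copies of them.

\begin{proposition}\label{prop:birch}
Let $k\ge3$, $m\in\{2,3\}$, $\vartheta=m/(m+k-2)$ and $r\ge m2^{k-1}$. Then, uniformly in real polynomials $P$ of degree less than $k$,
\[
\|e(P)K_{N,\theta}\|_{s\to s}\lesssim\min\{N,Q_N(\theta)^\vartheta\}^{-B/r}.
\]
\end{proposition}
\begin{proof}
Write $Q=Q_N(\theta)$. With a small constant $c>0$ depending on $F$, put
\[
H=c\min\{N,Q^\vartheta\},\qquad X=H^{1/m},\qquad\zeta=X^{k-2}N^{1-k}.
\]
We may assume $H\ge1$, since otherwise the claim is trivial. Then
\begin{equation}\label{eq:HX}
X^2\le cN,\qquad HX^{k-2}=H^{1/\vartheta}\le cQ .
\end{equation}
Let $S_h$ be as in Lemma \ref{lem:TT} for $K=e(P)K_{N,\theta}$. As $|S_h|\lesssim1$, it suffices to prove
\begin{equation}\label{eq:moment}
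\sum_{|h|\le4N}|S_h|^{m2^{k-2}}\lesssim N^nH^{-B}.
\end{equation}
For $\bh=(h_2,\dots,h_{k-1})$ let $\Phi(h,\bh)=\nabla\partial_h\partial_{h_2}\cdots\partial_{h_{k-1}}F$. This is a multilinear map with integer coefficients. As a function of any one of its $k-1$ arguments it is given by a symmetric matrix.

\smallskip\noindent\textbf{Step 1: differencing.}
We apply Weyl differencing $k-2$ times to $S_h$. The phase becomes $\theta\Phi(h,\bh)\cdot y$ plus a constant, and the amplitude becomes a product of translates of $\psi(\cdot/N)$. Summation by parts gives
\[
|S_h|^{2^{k-2}}\lesssim N^{-(k-2)n}\sum_{|\bh|\le4N}\big(1+N\dist{\theta\Phi(h,\bh)}\big)^{-n-1}.
\]
Let $Y=10N$ and divide $\TT^n$ into half-open cubes of side $1/Y$. Subtracting two values of $h_{k-1}$ for which $\theta\Phi(h,\bh)$ lies in the same cube, we get
\[
|S_h|^{2^{k-2}}\lesssim Y^{-(k-2)n}\,\#\big\{|\bh|<Y:\dist{\theta\Phi(h,\bh)}<1/Y\big\}.
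\]
Davenport's shrinking lemma \cite[Lemma 12.6]{dav} states that for a real symmetric $n\times n$ matrix $M$, and for $Y\ge2$, $0<\beta\le1/Y$ and $0<\sigma\le1$,
\begin{multline*}
\#\{x\in\ZZ^n:|x|<Y,\ \dist{Mx}<\beta\}\\
\le C_n\sigma^{-n}\,\#\{x\in\ZZ^n:|x|<\sigma Y,\ \dist{Mx}<\sigma\beta\}.
\end{multline*}
We use it with $\sigma=X/Y$ in each of $h_2,\dots,h_{k-1}$ in turn. The result is
\begin{equation}\label{eq:Eh}
|S_h|^{2^{k-2}}\lesssim X^{-(k-2)n}\,\#E_h,\qquad
E_h=\big\{|\bh|<X:\dist{\theta\Phi(h,\bh)}<\zeta\big\}.
\end{equation}

\smallskip\noindent\textbf{Step 2: shrinking the variable $h$.}
Let $Z_h=\{\bh\in\CC^{(k-2)n}:\Phi(h,\bh)=0\}$, and let $z_h$ be the number of integer points of $Z_h$ with $|\bh|<X$. We claim that
\begin{equation}\label{eq:shrink}
\sum_{|h|\le4N}(\#E_h)^m\lesssim(N/H)^n\sum_{|h|\le4H}z_h^m .
\end{equation}
For $|h|\le4N$ and $|\bh|<X$ we have $|\Phi(h,\bh)|\le C_0NX^{k-2}$, where $C_0\ge1$ depends only on $F$. Suppose that $j,j',a,a'$ are integers with $|j|,|j'|\le C_0NX^{k-2}$, $|j\theta-a|<\zeta$ and $|j'\theta-a'|<\zeta$. By \eqref{eq:HX},
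\[
|ja'-j'a|\le2C_0(X^2/N)^{k-2}<1,
\]
so $ja'=j'a$. Hence there is one rational number $\theta_0$ such that every such $j$ satisfies $j\theta_0\in\ZZ$ and $|j(\theta-\theta_0)|<\zeta$.

Fix integer points $\bh^1,\dots,\bh^m$ of norm less than $X$. Every $h$ with $|h|\le4N$ and $\bh^1,\dots,\bh^m\in E_h$ lies in $\Lambda\cap\Omega$, where
\begin{align*}
\Lambda&=\{h\in\ZZ^n:\theta_0\Phi(h,\bh^i)\in\ZZ^n\text{ for all }i\},\\
\Omega&=\{h\in\RR^n:|h|\le4N,\ |(\theta-\theta_0)\Phi(h,\bh^i)|\le\zeta\text{ for all }i\}.
\end{align*}
Here $\Lambda$ is a lattice and $\Omega$ is a symmetric convex body. Let $\sigma=H/N$. Since $\Omega$ is covered by $O(\sigma^{-n})$ translates of $\frac\sigma2\Omega$, taking differences gives
\[
\#(\Lambda\cap\Omega)\lesssim\sigma^{-n}\,\#(\Lambda\cap\sigma\Omega).
\]
If $h\in\Lambda\cap\sigma\Omega$, then $|h|\le4H$, and each coordinate $j$ of each $\Phi(h,\bh^i)$ satisfies
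\[
|j|\le C_0HX^{k-2}<Q,\qquad N^k\dist{j\theta}\le N^k\sigma\zeta=HX^{k-2}<Q.
\]
The definition of $Q$ forces $j=0$. Thus $\bh^1,\dots,\bh^m\in Z_h$. Summing over $\bh^1,\dots,\bh^m$ proves \eqref{eq:shrink}.

\smallskip\noindent\textbf{Step 3: counting dimensions.}
The set $V=\{(h,\bh)\in\CC^{(k-1)n}:\Phi(h,\bh)=0\}$ is a cone. Its intersection with the diagonal, a subspace of codimension $(k-2)n$, is a copy of $\{\nabla F=0\}$. Hence $\dim V\le(k-1)n-B$. For $0\le i\le(k-2)n$ the set
\[
V_i=\{h\in\CC^n:\dim Z_h=(k-2)n-i\}
\]
is constructible, and the theorem on the dimension of fibres gives $\dim V_i\le n-B+i$.

An affine algebraic set of dimension $l$ contains $O(Y^l)$ integer points of norm at most $Y$, for $Y\ge1$. The constant depends only on the ambient dimension and on the degrees of the defining equations (cf.\ \cite[Lemma 3.1]{birch}). We apply this to $Z_h$ and to the closure of $V_i$. Since $H=X^m$,
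\[
\sum_{|h|\le4H}z_h^m\lesssim\sum_iH^{n-B+i}X^{m((k-2)n-i)}\lesssim H^{n-B}X^{m(k-2)n}.
\]
Together with \eqref{eq:Eh} and \eqref{eq:shrink} this gives \eqref{eq:moment}.
\end{proof}

For sums of powers, $K_{N,\theta}$ is the $n$th tensor power of the kernel
\[
K^0_\theta(y)=N^{-1}\eta(y/N)e(\theta y^k),\qquad y\in\ZZ.
\]
Here we replace Weyl differencing by Vinogradov's mean value theorem. The extra saving $w_h$ in the proof below is obtained by averaging over translations, as in \cite[Section 5.2]{vau} and in Wooley's minor arc estimate \cite{woo1}.

\begin{proposition}\label{prop:diag}
If $k\ge3$ and $r\ge2(k-1)$, then
\[
\int_{\{Q_N>N\}}\|K^0_\theta\|_{s\to s}^{kr}\dd\theta\lesssim N^{-k+\epsilon}.
\]
\end{proposition}
\begin{proof}
Let
\[
S_h(\theta)=\frac1N\sum_{y\in\ZZ}\eta\Big(\frac yN\Big)\eta\Big(\frac{y+h}N\Big)e\big(\theta((y+h)^k-y^k)\big).
\]
Below, $h$ runs over $0<|h|\le4N$. By Lemma \ref{lem:TT} with $n=1$ it suffices to show that
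\begin{equation}\label{eq:mean}
\int_{\{Q_N>N\}}\Big(\sum_h|S_h(\theta)|^{k-1}\Big)^k\dd\theta\lesssim N^\epsilon .
\end{equation}
Put $v=k(k-1)$, and for $\beta\in\TT^{k-2}$ and $\alpha\in\TT$ define
\[
G(\beta,\alpha)=\frac1N\sum_{|y|\le3N}e\big(\beta_1y+\dots+\beta_{k-2}y^{k-2}+\alpha y^{k-1}\big),\qquad
I(\alpha)=\int_{\TT^{k-2}}|G(\beta,\alpha)|^v\dd\beta .
\]
Vinogradov's mean value theorem in degree $k-1$, see \cite{bdg,woo2}, says that
\begin{equation}\label{eq:vmv}
\int_\TT I(\alpha)\dd\alpha\lesssim N^{-v/2+\epsilon}.
\end{equation}
We set
\[
w_h(\theta)=N^{-1}\,\#\{z\in\ZZ:|z|\le N,\ \dist{vhz\theta}\le N^{2-k}\}\ge N^{-1},
\]
and claim that
\begin{equation}\label{eq:point}
|S_h(\theta)|^v\lesssim N^{(k-1)(k-2)/2}\,w_h(\theta)\,I(kh\theta).
\end{equation}

To see this, replace $y$ by $y+z$ in $S_h(\theta)$, where $1\le z\le N$. The new phase is a polynomial in $y$ with leading term $kh\theta y^{k-1}$. Let $\beta(z)$ be the vector of its coefficients of $y,\dots,y^{k-2}$. Then $\beta_{k-2}(z)=vhz\theta+vh^2\theta/2$. We remove the smooth amplitude by Fourier inversion, which shifts $\beta_1(z)$ by an amount independent of $z$. Jensen's inequality and averaging over $z$ give
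\[
|S_h(\theta)|^v\lesssim\sup_{\beta'\in\TT^{k-2}}\frac1N\sum_{z=1}^N|G(\beta(z)+\beta',kh\theta)|^v .
\]
The trigonometric polynomial $G^{v/2}$ has degree $O(N^j)$ in $\beta_j$. Reproducing it with de la Vall\'ee Poussin kernels and using the Cauchy--Schwarz inequality, we find
\[
|G(\beta,\alpha)|^v\lesssim N^{(k-1)(k-2)/2}\int_{\TT^{k-2}}
\frac{|G(\xi,\alpha)|^v}{(1+N^{k-2}\dist{\beta_{k-2}-\xi_{k-2}})^2}\dd\xi .
\]
An arc of length $N^{2-k}$ contains $\beta_{k-2}(z)$ for at most $Nw_h(\theta)$ values of $z$. This proves \eqref{eq:point}.

From \eqref{eq:vmv} and \eqref{eq:point} we obtain
\begin{equation}\label{eq:weighted}
\int_\TT|S_h(\theta)|^vw_h(\theta)^{-1}\dd\theta\lesssim N^{1-k+\epsilon}.
\end{equation}
Now let $Q_N(\theta)>N$. The planar lattice $\{(j,N^k(j\theta-a)):j,a\in\ZZ\}$ has covolume $N^k$, and its non-zero vectors have norm greater than $N$. So the number of its points of norm $O(N^2)$ is $O(1+N+N^{4-k})=O(N)$. Each $j\ne0$ of size $O(N^2)$ has $O(N^\epsilon)$ representations $j=vhz$. Adding the terms with $z=0$, we get $\sum_hw_h(\theta)\lesssim N^\epsilon$. By H\"older's inequality and $w_h\ge N^{-1}$,
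\[
\Big(\sum_h|S_h|^{k-1}\Big)^k\le\Big(\sum_hw_h\Big)^{k-1}\sum_h|S_h|^vw_h^{1-k}
\lesssim N^{k-2+\epsilon}\sum_h|S_h|^vw_h^{-1}.
\]
There are $8N$ values of $h$, so \eqref{eq:mean} follows from \eqref{eq:weighted}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
\textbf{Case (a).}
We have $\|K_{N,\theta}\|_{s\to s}\le\|K_\theta^0\|_{s\to s}^n$, and interpolation with $\ell^1$ gives
\begin{equation}\label{eq:interp}
\|K^0_\theta\|_{s\to s}\lesssim\|K^0_\theta\|_{2\to2}^{2/r}.
\end{equation}
By Hua's estimate \cite[Theorem 7.1]{vau}, for $(a,q)=1$ the Fourier coefficients of the $q$-periodic function $e(ay^k/q)$ are $O(q^{-1/k+\epsilon})$. Let $\theta$ be as in \eqref{eq:param}, let $U=\max\{1,|u|\}$, and suppose $qU\le N$. Van der Corput's lemma and integration by parts give
\[
\Big|\int_\RR\eta(x)e(ux^k+\xi x)\dd x\Big|\lesssim U^{-1/k}(1+|\xi|/U)^{-2}.
\]
Hence, by Poisson summation,
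\[
\|K^0_\theta\|_{2\to2}\lesssim q^{-1/k+\epsilon}U^{-1/k}\sup_{\xi\in\RR}\sum_{l\in\ZZ}\Big(1+\frac{N|\xi+l/q|}U\Big)^{-2}
\lesssim(qU)^{-1/k+\epsilon}.
\]
With \eqref{eq:interp} this proves \eqref{eq:H1}.

Hua's estimate and interpolation also give $\|e(ay^k/p^j)\|_{(s)}\lesssim p^{-j\gamma/n}$. The substitution $y=py'$ shows that
\[
\|e(ay^k/p^j)\ind{p\mid y}\|_{(s)}\lesssim p^{-1}p^{-\max\{j-k,0\}\gamma/n}\le p^{-j\gamma/n},
\]
because $k\gamma/n\le1$. The product over the coordinates gives \eqref{eq:H2}.

If $k=2$, the set $\{Q_N>N\}$ is empty by Dirichlet's theorem. If $k\ge3$, the same theorem provides for each $\theta$ in this set a reduced fraction with $N<q\le N^{k-1}$ and $|\theta-a/q|\le q^{-2}$. Weyl's inequality \cite[Lemma 2.4]{vau} then gives $\|K^0_\theta\|_{2\to2}\lesssim N^{-2^{1-k}+\epsilon}$. We use this bound and \eqref{eq:interp} for $\|K_\theta^0\|_{s\to s}^{n-kr}$, and Proposition \ref{prop:diag} for the remaining power. As $n>kr$, we obtain \eqref{eq:H3}.

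\smallskip\noindent\textbf{Case (b).}
Proposition \ref{prop:birch} gives \eqref{eq:H1}, and also
\begin{equation}\label{eq:all}
\|K_{N,\theta}\|_{s\to s}\lesssim Q_N(\theta)^{-\gamma}+N^{-B/r}
\end{equation}
for all $\theta$. Now \eqref{eq:H3} follows from \eqref{eq:tail}.

For periodic $\chi$ we have $\|\chi\|_{(s)}\int\psi\le\liminf_{N\to\infty}\|\chi\psi_N\|_{s\to s}$, as one sees by testing on periodic functions truncated to large cubes. Moreover $Q_N(a/q)=q$ for $(a,q)=1$ and large $N$. So Proposition \ref{prop:birch} implies
\begin{equation}\label{eq:complete}
\|e(aF/q+P)\|_{(s)}\lesssim q^{-\vartheta B/r}
\end{equation}
whenever $\deg P<k$ and the function on the left is periodic. This holds for every form of degree $k$, whatever its rank.

Let $q=p^j$, $d\in\mathscr D_q$, $J=\{i:d_i=p\}$ and $l=\#J$. If $l=0$, then \eqref{eq:H2} is contained in \eqref{eq:complete}. Let $l\ge1$.

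Suppose first that $j\le2k$. Setting $y_i=0$ for $i\in J$ turns $F$ into a form in $n-l$ variables of rank at least $B-2l$. Indeed, $l$ further homogeneous equations cut its singular locus down to a subset of $\{\nabla F=0\}$. We freeze the variables $y_i$, $i\in J$, and apply \eqref{eq:complete} in the others, or the trivial bound if $B\le2l$. The frozen variables are all divisible by $p$ with probability $p^{-l}$. Thus
\[
\|\chi_{a/q,d}\|_{(s)}\lesssim p^{-l}p^{-j\vartheta(B-2l)/r}\le p^{-j\gamma},
\]
since $2j\vartheta\le4k\vartheta\le4m\le r$.

Suppose next that $j>2k$. We write $y=z+py'$ with $z\in\{0,\dots,p-1\}^n$, and apply \eqref{eq:complete} in $y'$ for each $z$. The part of degree $k$ of the phase is $aF(y')/p^{j-k}$, and a proportion $p^{-l}$ of the vectors $z$ contributes. Hence
\[
\|\chi_{a/q,d}\|_{(s)}\lesssim p^{-l}p^{-(j-k)\gamma}\le p^{-1-j\gamma/2}.\qedhere
\]
\end{proof}

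\section{Maximal estimates}\label{sec:4}
In estimating $A_*f$ and $A'_*f$ we may assume that $f\ge0$ and $N\in\DD$. For a weight $\nu\ge0$ on $\ZZ^n$, orthogonality of characters gives
\begin{equation}\label{eq:circle}
\sup_{\lambda\in\ZZ}N^{k-n}\sum_{\substack{|y|\le N\\F(y)=\lambda}}\nu(y)f(x-y)
\le N^k\int_\TT\big|(\nu K_{N,\theta})*f(x)\big|\dd\theta .
\end{equation}
Let $\kappa=1/(3n+15)$. The \emph{major} and \emph{minor arcs} are
\[
\mathfrak M_N=\{\theta\in\TT:Q_N(\theta)\le N^\kappa\},\qquad\mathfrak m_N=\TT\setminus\mathfrak M_N .
\]

\begin{proposition}\label{prop:major}
Suppose that \eqref{eq:H1} and \eqref{eq:H2} hold for an exponent $s_0\in(1,2)$ and some $\gamma>2$. For $N\in\DD$ let
\[
\nu^N=\sum_{\pr b\le N^\kappa}w_N(b)c_b ,
\]
where $b$ has square-free coordinates and, for every $\epsilon>0$, $|w_N(b)|\lesssim\pr b^{-1+\epsilon}$ uniformly in $N$. Then for $s\in(s_0,2]$
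\[
\Big\|\sup_{N\in\DD}N^k\int_{\mathfrak M_N}\big|(\nu^NK_{N,\theta})*f\big|\dd\theta\Big\|_{\ell^s}\lesssim\|f\|_{\ell^s}.
\]
\end{proposition}
\begin{proof}
Finitely many $N$ can be discarded, so let $N^\kappa\ge2$. For $u\in\RR$ put $U=\max\{1,|u|\}$ and $\Psi^u=\psi\,e(uF)$. If $\theta$ is as in \eqref{eq:param}, homogeneity gives
\[
K_{N,\theta}=e(aF/q)\Psi^u_N .
\]
The function $\Psi^u$ satisfies \eqref{eq:Psi}. Only the last condition needs an argument. For fixed $u$ and large $N$ we have $Q_N(uN^{-k})=U$, so $\|\Psi^u_N\|_{s_0\to s_0}\lesssim U^{-\gamma}$ by \eqref{eq:H1}. We test this bound on $f(\cdot/N)$ and $g(\cdot/N)$ with $f,g\in C_c^\infty(\RR^n)$, and pass to the limit in the Riemann sums.

Each index in the expansion of $\nu^N$ factors uniquely as $gb$, with $g\in\mathscr D_q$ and $(\pr b,q)=1$. We write $c_{gb}=c_gc_b$ and expand $c_g$ by \eqref{eq:mob}. For $d\mid g$ we have $|w_N(gb)|\pr d\lesssim q^\epsilon\pr b^{-1+\epsilon}$, and there are $O(q^\epsilon)$ vectors $g$. Therefore
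\[
\big|(\nu^NK_{N,\theta})*f\big|\lesssim q^\epsilon\sum_{d\in\mathscr D_q}\ \sum_{1\le2^t\le N^\kappa}2^{-(1-\epsilon)t}
\sum_{b\in\mathscr B_t(q)}\big|(\chi_{a/q,d}\,c_b\Psi_N^u)*f\big| .
\]
For $\theta\in\mathfrak M_N$ and $2^t\le N^\kappa$ we have $(2^{t+1}qU)^{n+5}\le N$, so Theorem \ref{thm:block} applies. Since $N^k{\rm d}\theta={\rm d}u$, the norm to be estimated is at most a constant times
\[
\Big(\sum_{q\ge1}q^\epsilon\sum_{a\in A_q}\sum_{d\in\mathscr D_q}\|\chi_{a/q,d}\|_{(s_0)}\Big)
\Big(\sum_{t\ge0}2^{(\epsilon-\delta)t}\Big)\Big(\int_\RR U^{-1-\delta}\dd u\Big)\|f\|_{\ell^s}.
\]
Take $\epsilon<\min\{\delta,\gamma/2-1\}$. The second and third factors are finite. The function $\chi_{a/q,d}$ is a product of functions of the same kind attached to the prime powers exactly dividing $q$. By \eqref{eq:crt} and \eqref{eq:H2}, the first factor is at most
\[
\prod_{p\in\PP}\Big(1+C\sum_{j\ge1}p^{j(1+\epsilon)}\big(p^{-j\gamma}+p^{-1-j\gamma/2}\big)\Big)
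\le\prod_{p\in\PP}\big(1+C'p^{\epsilon-\gamma/2}\big)<\infty .\qedhere
\]
\end{proof}

We now prove the positive parts of Theorems \ref{thm:A} and \ref{thm:B}. In the former, $B=n$. It is enough to treat $s\in(B/(B-k),2]$. Indeed, the kernels are non-negative, so the $\ell^2$ bound controls their $\ell^1$ norms. This gives the $\ell^\infty$ bound, and interpolation gives the rest.

Choose $s_0\in(B/(B-k),s)$ so close to $B/(B-k)$ that its conjugate exponent $r<B/k$ satisfies $r\ge2(k-1)$ in Theorem \ref{thm:A}, and $r\ge2^k$ in Theorem \ref{thm:B}. Since $2B/(kr)>2$, Theorem \ref{thm:kernel} applies to $s_0$, in case (a) or in case (b) with $m=2$. Hence Proposition \ref{prop:major} is available. Furthermore, by \eqref{eq:tail}, \eqref{eq:H1} and \eqref{eq:H3}, there is $\delta_0\in(0,\kappa)$ such that
\begin{equation}\label{eq:minor}
N^k\int_{\mathfrak m_N}\|K_{N,\theta}\|_{s\to s}\dd\theta\le N^k\int_{\mathfrak m_N}\|K_{N,\theta}\|_{s_0\to s_0}\dd\theta\lesssim N^{-\delta_0}.
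\end{equation}

\subsection{The integer points}
We use \eqref{eq:circle} with $\nu=1$. The major arcs are covered by Proposition \ref{prop:major} with $\nu^N=1$. On the minor arcs we replace the supremum over $N\in\DD$ by a sum and apply \eqref{eq:minor}. Thus $A_*$ is bounded on $\ell^s(\ZZ^n)$. \qed

\subsection{The prime points}
We majorize the primes by Selberg's sieve. The expansion of this majorant in Ramanujan sums is due to Ramar\'e and Ruzsa \cite{rr}, see also \cite{gt}. We include the short proof.

\begin{lemma}\label{lem:sieve}
For every $R\ge1$ there is a non-negative function
\[
\beta_R(y)=\sum_{b\le R^2}w(b)c_b(y),\qquad y\in\ZZ,
\]
such that $|w(b)|\le\mu(b)^2\tau(b)^2/\varphi(b)$, and $\beta_R(\pm p)\ge\log R$ for all primes $p>R$.
\end{lemma}
\begin{proof}
Let $W=\sum_{d\le R}\mu(d)^2/\varphi(d)$, so that $W\ge\log R$, and put
\[
\beta_R(y)=\frac1W\Big(\sum_{d\le R}\frac{\mu(d)}{\varphi(d)}c_d(y)\Big)^2 .
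\]
If $p>R$, then $c_d(\pm p)=\mu(d)$ for $d\le R$, and so $\beta_R(\pm p)=W$. For square-free $d_1,d_2$ let $b_i=d_i/(d_1,d_2)$, $i=1,2$. The identity $c_p^2=(p-1)+(p-2)c_p$ gives
\[
c_{d_1}c_{d_2}=\sum_{b_3l=(d_1,d_2)}\varphi(l)\Big(\prod_{p\mid b_3}(p-2)\Big)c_{b_1b_2b_3}.
\]
After division by $\varphi(d_1)\varphi(d_2)$, the coefficient of $c_b$, where $b=b_1b_2b_3$, is at most $1/(\varphi(b)\varphi(l))$. The sum of $1/\varphi(l)$ over square-free $l\le R$ equals $W$, and $b$ has at most $\tau(b)^2$ factorizations into three factors.
\end{proof}

Let $R=N^{\delta_0/(4n)}$, and define
\[
\nu^N(y)=\prod_{i=1}^n\beta_R(y_i),\qquad\tilde\nu^N(y)=(\log N)^n\sum_{i=1}^n\ind{|y_i|\le R}.
\]
Then $(\log N)^n\ind{(\pm\PP)^n}\lesssim\nu^N+\tilde\nu^N$, and we use \eqref{eq:circle} for both weights.

Each of them has the form $\int_{\TT^n}e(\xi\cdot y)\dd\omega(\xi)$ for a measure $\omega$ of total variation $O(R^{3n})$. For $\nu^N$ this follows from $\sum_{b\le R^2}\tau(b)^2\lesssim R^3$. For $\tilde\nu^N$ it follows from $\ind{y_i=z}=\int_\TT e(\xi(y_i-z))\dd\xi$. Modulations do not change the norm of a convolution operator. So by \eqref{eq:minor} the minor arcs contribute an operator of norm $O(R^{3n}N^{-\delta_0})=O(N^{-\delta_0/4})$, which is summable over $N\in\DD$.

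On the major arcs, $\nu^N$ satisfies the hypotheses of Proposition \ref{prop:major}, because $R^{2n}\le N^\kappa$. For $\tilde\nu^N$ the trivial bound suffices:
\[
N^k\int_{\mathfrak M_N}\|\tilde\nu^NK_{N,\theta}\|_{\ell^1}\dd\theta\lesssim N^{2\kappa}(\log N)^n\frac RN\lesssim N^{-1/2}.
\]
Thus $A'_*$ is bounded on $\ell^s(\ZZ^n)$. \qed

\section{The endpoint}\label{sec:5}
We first prove the negative statements in Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. Let $f=\ind{\{0\}}$ and $s\le n/(n-k)$. Taking $N=|x|$ and $\lambda=F(x)$, we get $A_*f(x)\ge|x|^{k-n}$ for $x\ne0$. Hence $A_*f\notin\ell^s(\ZZ^n)$. Similarly, for every $N\ge2$ we have $A'_*f\ge N^{k-n}(\log N)^n$ on a set of $\gtrsim(N/\log N)^n$ points. Therefore
\[
\|A'_*f\|^s_{\ell^{s,\infty}}\gtrsim\sup_{N\ge2}N^{n-(n-k)s}(\log N)^{n(s-1)}=\infty .
\]
For the remaining estimate we use Bourgain's summation argument \cite{bou}, as in \cite{ion}.

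\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $s_*=B/(B-k)$. Its conjugate exponent is $B/k>3\cdot2^{k-1}$. We apply Theorem \ref{thm:kernel}(b) with $m=3$. At $r=B/k$ we have $\gamma=3k/(k+1)\ge9/4$, so the theorem is valid for all exponents near $s_*$, on either side. Choose $s_0<s_*<s_1$ close to $s_*$, with conjugate exponents $r_0$ and $r_1$. By Proposition \ref{prop:major}, the major arcs in \eqref{eq:circle} with $\nu=1$ give an operator bounded on $\ell^{s_*}$.

For the minor arcs let
\[
T_Nf=N^k\int_{\mathfrak m_N}|K_{N,\theta}*f|\dd\theta .
\]
If $s_0$ and $s_1$ are close enough to $s_*$, then \eqref{eq:all} and \eqref{eq:tail} give
\[
\|T_Nf\|_{\ell^{s_i}}\lesssim\big(N^{-\kappa/8}+N^{k-B/r_i}\big)\|f\|_{\ell^{s_i}}\lesssim N^{k-B/r_i}\|f\|_{\ell^{s_i}},\qquad i=0,1.
\]
The exponent $k-B/r_i$ is positive for $i=0$ and negative for $i=1$. Define $Y$ by $Y^{k-B}=\alpha$. We estimate the sum over $N\le Y$ in $\ell^{s_0}$ and the sum over $N>Y$ in $\ell^{s_1}$. By Chebyshev's inequality,
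\[
\#\Big\{x:\sum_{N\in\DD}T_N\ind{E}(x)>\alpha\Big\}
\lesssim\sum_{i=0}^1\big(\alpha^{-1}Y^{k-B/r_i}\big)^{s_i}\,\#E=2Y^B\,\#E=2\alpha^{-s_*}\,\#E .\qedhere
\]
\end{proof}

\end{document}
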